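\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,tcolorbox}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\Resample}{\textsc{Resample}\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vbl}{\mathsf{vbl}}
\newcommand{\lev}{\mathsf{top}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{\bfseries The Price of Small Messages for the\\ Distributed Lov\'asz Local Lemma}
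\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The constructive Lov\'asz local lemma (LLL) with a polynomial criterion was recently solved in $\poly\log\log n$ rounds of the \LOCAL model. We prove that this is impossible in \CONGEST. There, randomized algorithms need $\log^{\Omega(1)} n$ rounds under every polynomial criterion, even if the network is the dependency graph and each variable is one fair bit on an edge. The previous lower bound was $\Omega(\log\log n)$.

When the network joins each event to its variables, we determine the exponent for polylogarithmic degree $d$. We show that $\widetilde\Omega(\log^{1/3}n)$ rounds are necessary, that $O(\log^{1/3+\eps}n)$ rounds suffice under a polynomial criterion, and that the complexity is $\widetilde\Theta(\log^{1/3}n)$ under the criterion $p\le d^{-C\log\log n}$. The lower bounds hide a long chain of constraints in the Cayley graph of a small cancellation group. The algorithm repairs an assignment with noise that fades out slowly.
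\end{abstract}

\tableofcontents

\section{Introduction}

The task in the constructive Lov\'asz local lemma (LLL) is to assign values to independent random variables so that none of a given family of bad events holds. Each event has probability at most $p$ and shares variables with at most $d$ others. A solution exists if $ep(d+1)\le 1$ \cite{EL75}. Distributed algorithms usually assume a \emph{polynomial criterion} $p\le d^{-C}$. In this form the LLL is the main tool for problems that cannot be solved greedily, and it is complete for sublogarithmic computation on bounded-degree graphs \cite{CP19}.

With unbounded messages its complexity is now known up to a polynomial. Flin, Ghaffari, Halld\'orsson, Maus and Nolin \cite{FGHMN26} solve every instance with $pd^{1000}<1$ in $\poly\log\log n$ rounds of \LOCAL, and $\Omega(\log\log n)$ rounds are necessary \cite{BFH16}.

With small messages, such running times are known only in special cases. Halld\'orsson and Maus \cite{HM24} achieve one for $\Delta$-coloring in \CONGEST. In the critical range of polylogarithmic degrees, they reduce the problem to several LLLs, each tailored to one of two special-purpose solvers from \cite{HMP24}. For general instances in this range, the fastest algorithm is still the $O(\log n/\log\log n)$-round algorithm of Chung, Pettie and Su \cite{CPS17}. This raises the following question.

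\begin{tcolorbox}
Can every LLL with a polynomial criterion be solved in $\poly\log\log n$ rounds with small messages, at least when each event can talk directly to its variables?
\end{tcolorbox}

We show that the answer is no. An \emph{edge instance} has one event at each node of the network and one fair bit on each edge, and each event is a function of the incident bits. Thus the network is the dependency graph, as in sinkless orientation.

\begin{theorem}\label{thm:edge}
Let $\log n\le 1/p\le 2^{\log^{1/5}n}$. Any randomized \CONGEST algorithm that w.h.p.\ solves all edge instances with $d=O(\log^{160}n)$ and event probabilities at most $p$ needs $\Omega\big((\log n/\log^4(1/p))^{1/9}\big)$ rounds.
\end{theorem}

The degree does not depend on $p$. So the bound is $\widetilde\Omega(\log^{1/9}n)$ under every polynomial criterion, where the tilde hides $\poly\log\log n$ factors. Together with \cite{FGHMN26}, this separates the \LOCAL and \CONGEST complexities of the LLL exponentially.

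The other natural network for an LLL is its \emph{incidence network}. It has a node for every event and every variable, and links each event to its variables. There we find the correct exponent.

\begin{theorem}\label{thm:incidence}
Let $\log n\le 1/p\le n^{o(1)}$. Any randomized \CONGEST algorithm on the incidence network that w.h.p.\ solves all instances over fair bits with $d=O(\log^{160}n)$ and event probabilities at most $p$ needs $\Omega\big((\log n/\log(1/p))^{1/3}\big)$ rounds.
\end{theorem}

Throughout the paper, $d\ge2$ also bounds the number of variables of an event and the number of values of a variable.

\begin{theorem}\label{thm:upper}
Let $1\le\lambda\le\log\log n$ be an integer. There is a randomized \CONGEST algorithm on the incidence network that w.h.p.\ solves every instance with $p\le d^{-2400\lambda}$ in
\[
\big((\log d\cdot\log n)^{1/3}+\log^2 d\big)\cdot\log^{1/\lambda}n\cdot\poly\log\log n\quad\text{rounds.}
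\]
\end{theorem}

\begin{corollary}\label{cor:main}
The following holds in \CONGEST on the incidence network.
\begin{enumerate}
\item For every $\eps>0$ there is a $C$ such that instances with $p\le d^{-C}$ can be solved in $O(\log^{1/3+\eps}n)$ rounds if $d\le\poly\log n$, and in $O(\log^{2/3+\eps}n)$ rounds for every $d$.
\item For $d=\log^c n$ with a constant $c>160$, the randomized complexity under the criterion $p\le d^{-2400\log\log n}$ is $\widetilde\Theta(\log^{1/3}n)$.
\end{enumerate}
\end{corollary}

The solvers of \cite{HMP24} used in \cite{HM24} assume polylogarithmic degree and a criterion $p\le d^{-\Theta(\log\log n)}$. They also assume that the instance is \emph{simulatable}, which roughly means that events can test themselves, aggregate short messages, and evaluate conditional probabilities. Our hard instances meet all of these assumptions, since each event is adjacent to its bits. Hence the further structural assumptions of these solvers cannot be dropped.

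Some gaps remain. Theorem~\ref{thm:upper} applies to edge instances, where it leaves the exponent between $1/9$ and $1/3$. We also do not know whether the $\eps$ in Corollary~\ref{cor:main} is needed, or what the exponent is for large $d$.

\subparagraph{The model.} The network has $n$ nodes with distinct $O(\log n)$-bit identifiers, and computation proceeds in synchronous rounds. In \CONGEST each link carries $O(\log n)$ bits per round, and in \LOCAL there is no limit. Local computation and sampling are free. All nodes know $n$, $d$ and $p$. An event node knows its event, the distributions of its variables, and which link belongs to which variable. A variable node knows its distribution and outputs its value. In an edge instance, both endpoints output the bit of an edge. ``With high probability'' (w.h.p.) means failure probability at most $n^{-a}$ for a constant $a\ge1$ of our choice.

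\subsection{Overview of Previous Approaches}

Resampling algorithms \cite{MT10,CPS17} repeatedly redraw the variables of violated events. They need little bandwidth. However, one repair can break a neighbor, whose repair breaks the next, and such chains reach length $\Theta(\log_{1/p}n)$.

Faster algorithms use shattering, which goes back to Beck \cite{Beck91}. They fix most variables, leave small regions undecided, and solve a new LLL on each region. The difficulty lies at the border of a region, where an event keeps some of its values and loses others. It may then have a large conditional probability.

One remedy is to fix variables in many small batches. This takes time polynomial in $d$ \cite{FG17,GHMN26,Dav23} and can be done in \CONGEST \cite{MU21}. Another is to assume that events tolerate the loss of values \cite{GHK18,Dav23,HMP24}. The algorithm of \cite{FGHMN26} needs no such assumption. Each event inspects the topology around it, lists the borders that could pass through it, and tests itself against all of them. This step uses large messages, and our lower bounds show that no fast substitute for it exists.

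\subsection{Our Approach}

\subparagraph{A rigid chain.} Take a layered graph with $L$ layers of arcs in which each inner vertex has $s$ incoming and $s$ outgoing arcs. Each arc carries a flow of $\pm1$. We require flow conservation up to an error of $s/(2L)$ at every vertex outside the last layer. A random flow violates such a constraint with probability $\exp(-\Omega(s/L^2))$, so we can take $s\approx L^2\log(1/p)$. No solution has flow $+1$ on all arcs of the last layer. But the reason for this is the first layer, which is far away. An algorithm that is unaware of the chain should output the all-$(+1)$ flow with probability about $2^{-m}$, where $m$ is the number of arcs. With one vertex per layer we have $m\approx L^3\log(1/p)$, which explains the exponent $1/3$.

\subparagraph{Hiding the chain.} We give every event far more constraints than it can communicate. We also route far more potential chains through every event than it can learn about. The event then does not know which constraint matters, and the rest of the network does not know which chain does. This needs a highly symmetric network that is packed with random-looking chains and has no shortcuts between their ends. We get it from Gromov's graphical small cancellation theory \cite{Gro03}.

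The failure probability $2^{-m}$ is much smaller than the chance that the algorithm finds the chain. So a bound on statistical distance would not suffice. We use an exact change of measure on transcripts, in the spirit of the rectangle arguments for set disjointness \cite{BFS86,Raz92}.

\subparagraph{The algorithm.} We replace the sharp border by a slope. Variables near a violated event are redrawn, and those further away receive noise whose strength drops by a factor $e^{-\delta}$ per hop. We prove that, after enlarging each event slightly, the probability that a given slope endangers it is only $p^{\Omega(1/\delta^2)}$. The enlarged event can be computed without knowing the topology. Consequently only about $\delta^2\log n$ independent events per region are endangered, and we flatten the slope around them as they appear. The time is about $1/\delta+\delta^2\log n$, which again leads to the exponent $1/3$.

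\subparagraph{Further related work.} On bounded-degree graphs, locally checkable problems that take sublogarithmic time in \LOCAL take $\poly\log\log n$ time in \CONGEST \cite{MU21}. At logarithmic time the two models can differ exponentially \cite{BCMOS21}. Vertex splitting is another special LLL with a fast \CONGEST algorithm \cite{HMN22}. Cayley graphs were used for distributed lower bounds of a different kind in \cite{GHS13}. The last two phases of our algorithm use known methods: the clustering of \cite{RHG23,GGR21}, the color-by-color fixing of \cite{FG17}, and parallel repetition on small regions \cite{Gha19,HMP24}.

\subparagraph{Outline.} Section~\ref{sec:prelim} collects tools. Section~\ref{sec:lower} proves both lower bounds, given the networks that we build in Section~\ref{sec:hosts}. Section~\ref{sec:upper} presents the algorithm, given the enlarged events that we build in Section~\ref{sec:guards}.

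\section{Preliminaries: Small Cancellation, Ruling Sets, Resampling}\label{sec:prelim}

We write $\vbl(B)$ for the variables of an event $B$. The \emph{dependency graph} $G$ joins two events if they share a variable, and $G^k$ joins events at distance at most $k$. Adjacency and distances between events refer to $G$ unless we speak of network distance.

\subparagraph{Labelled graphs.} Let $\Theta$ be a graph whose edges are oriented and labelled by generators. Traversing an edge labelled $a$ reads the \emph{letter} $a$ or $a^{-1}$, depending on the direction. The group $\Gamma(\Theta)$ has these generators, and its relators are the words read on cycles of $\Theta$. Its Cayley graph joins $g$ to $ga$ for each generator $a$. The following is the case of Gromov's theorem in which all ``pieces'' have length one. See \cite{Oll06} and, for the version used here, \cite[Section~2]{GS18}.

\begin{lemma}[Small cancellation \cite{Gro03,Oll06,GS18}]\label{lem:gromov}
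Let $\Theta$ have girth at least $7$. Suppose that (i) the edges at any one vertex read distinct letters when leaving it, and (ii) no two distinct paths of length two read the same word. Then every component of $\Theta$ has a label-preserving isometric embedding into the Cayley graph of $\Gamma(\Theta)$.
\end{lemma}

\begin{lemma}[Ruling sets \cite{Gha19}]\label{lem:ruling}
For constant $k$, there is an $O(\log\log n)$-round \CONGEST algorithm that w.h.p.\ finds a set of nodes with pairwise distances above $k$ such that every node is within distance $O(\log\log n)$ of the set.
\end{lemma}

\subparagraph{Resampling.} The procedure \Resample of \cite{CPS17} first samples all variables. In each iteration, every violated event whose identifier is smaller than those of all its violated neighbors redraws its variables. An iteration takes $O(1)$ rounds on the incidence network. This is a partial execution of the Moser--Tardos algorithm. So \cite[Theorem~1.1]{HSS11}, with all weights equal to $1/(d+1)$, gives the following.

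\begin{lemma}[\cite{HSS11}]\label{lem:hss}
Let $ep(d+1)\le1$, and let $A$ be any event determined by the variables of $k$ bad events. After any number of iterations of \Resample, $A$ holds with probability at most $(1+1/d)^{k(d+1)}\Pr(A)\le4^k\Pr(A)$.
\end{lemma}

Part (a) of the next lemma is from \cite{CPS17}. We adapt the witness argument of \cite{MT10,CPS17} to get part (b) as well. We use that a graph with $N$ vertices and degree at most $d$ has at most $Nd^{2y}$ connected sets of size at most $y$, as each is traced by a walk of length at most $2y-2$.

\begin{lemma}[Resampling]\label{lem:resample}
Run $R\ge1$ iterations of \Resample on an instance with at most $N$ events and $p\le d^{-50}$. For each integer $u\ge1$, the following holds with probability at least $1-Nd^{-u}$.
\begin{enumerate}
\item[(a)] If $R\ge u$, no event is violated at the end.
\item[(b)] Every independent set of events that are violated at the end, if connected in $G^{7R}$, is contained in a connected set of at most $10u$ events.
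\end{enumerate}
\end{lemma}

\begin{proof}
Draw an infinite sequence of samples for each variable in advance. Let $I_t$ be the set of events that redraw in iteration $t$, and define $I_{R+1}$ in the same way. For $t\ge2$, every $B\in I_t$ has a \emph{parent} in $I_{t-1}$ within distance $2$. Otherwise iteration $t-1$ changed no variable of $B$ or of its neighbors, and then $B$ itself would be in $I_{t-1}$.

Let $C\ne\emptyset$ be a set as in (b). Extend it to a maximal independent set $J$ of events violated at the end. The \emph{tokens} are the pairs $(B,t)$ with $B\in I_t$ and $t\le R$, and the pairs $(B,R+1)$ with $B\in J$. Link two tokens if their events are within distance $3$. Let $U$ be the union of the linked components that meet $C\times\{R+1\}$, and let $v=|U|$.

Each of these components has at least $R$ tokens. Indeed, from an event of $C$ we can follow violated neighbors of decreasing identifier to a member of $I_{R+1}$. Every event on this path is within distance $1$ of $J$. From its end we follow parents down to $I_1$. Hence $v\ge R$, and $U$ has at most $v/R$ components. It follows that the events of $U$ lie in a connected set $Y$ of size at most $3v+7R\cdot v/R=10v$. So (a) and (b) hold unless some such $U$ has $v\ge u$.

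We count the possible sets $U$ of size $v$. There are at most $Nd^{20v}$ choices for $Y$, and $4^{10v}\le d^{20v}$ choices for the tokens with times $1$ and $R+1$. Each other token has its parent in $U$. We specify these tokens by listing the children of every token in breadth-first order. This is a string of $v(d^2+1)$ bits with at most $v$ ones, and there are at most $(e(d^2+1))^v\le d^{4v}$ such strings. The total is at most $Nd^{44v}$.

The set $U$ contains every token that shares a variable with one of its tokens. So $U$ determines on which samples each of its tokens is violated, and different tokens use disjoint samples. A fixed $U$ therefore occurs with probability at most $d^{-50v}$. Finally, $\sum_{v\ge u}Nd^{-6v}\le Nd^{-u}$.
\end{proof}

\section{Lower Bounds in CONGEST}\label{sec:lower}

In this section we prove Theorems~\ref{thm:edge} and~\ref{thm:incidence} together. We speak of the \emph{edge setting} and the \emph{incidence setting}. Bits take the values $\pm1$, and $n$ is large.

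\subsection{Templates, Hosts and Constraints}

We use the parameters
\[
t=2\lceil\log^2n\rceil,\qquad D=t^{40},\qquad K=t^{45}.
\]
For an integer $L$, let $s$ be the least power of two with $s\ge16L^2\ln(4K/p)$. As $p\le1/\log n$, we have $s=\Theta(L^2\log(1/p))$. Choose the largest $L$ such that $16s^4L\le\frac14\log n$ in the edge setting, and such that $sL\le\frac14\log n$ in the incidence setting. Then $L\to\infty$, $L\le\log^{1/3}n$, and $L$ has the order claimed in the respective theorem.

\begin{definition}[Template]
A \emph{template} of width $w$ is a connected directed multigraph with layers $U_0,\dots,U_L$ of $w$ vertices each. All arcs go from one layer to the next. Vertices outside $U_L$ have out-degree $s$, and vertices outside $U_0$ have in-degree $s$. The vertices of $U_1,\dots,U_{L-1}$ are \emph{inner}. There are $m=wsL$ arcs.

A \emph{port map} $\Lambda$ gives each vertex $u$ and incident arc $e$ a number $\Lambda(u,e)\in[D]$. A random port map is \emph{fair} if, for each fixed $u$, the numbers $\Lambda(u,e)$ are independent and uniform.
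\end{definition}

\begin{definition}[Host]
A \emph{host} is a possibly infinite network of maximum degree $D$ for the given setting, in which the bad events are not yet specified. Each event node has $D$ variables, reached through \emph{ports} $1,\dots,D$. Each variable has a \emph{home}, which is its own node or a designated endpoint of its edge. We require that any event node can be mapped to any other by an automorphism that preserves homes and the port numbers of all nodes.

A \emph{copy} of the template with port map $\Lambda$ is a map $\phi$ of vertices to distinct event nodes and of arcs to variables such that:
\begin{enumerate}
\item for each $u$ the ports $\Lambda(u,e)$ are distinct, and port $\Lambda(u,e)$ of $\phi(u)$ leads to $\phi(e)$;
\item the network distance between $\phi(U_0)$ and $\phi(U_L)$ is at least $L/3$.
\end{enumerate}
\end{definition}

The next lemma is proven in Section~\ref{sec:hosts}. Its bounds on the width give $m\le\frac14\log n$ in both settings.

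\begin{lemma}[Hosts]\label{lem:hosts}
There is a template, with $w\le16s^3$ in the edge setting and $w=1$ in the incidence setting, and a fair distribution of port maps with the following property. To each sequence $\mathbf\Lambda=(\Lambda_1,\dots,\Lambda_K)$ of independent samples one can assign a host and a set of \emph{clean} indices such that:
\begin{enumerate}
\item each index is clean with probability $1-o(1)$;
\item for each clean $i$, the host contains a copy $\phi_i$ with port map $\Lambda_i$.
\end{enumerate}
\end{lemma}

\subparagraph{Constraints.} A \emph{literal} is a pair $(v,z)\in[D]\times\{\pm1\}$. Its value at an event node is $z$ times the bit at port $v$. A \emph{constraint} is a sequence of $2s$ literals. It is violated if its ports are distinct and the sum of its values exceeds $\theta=s/(2L)$ in absolute value. Each event node receives a \emph{list} of $K$ constraints, and its bad event is that one of them is violated.

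A few nodes will receive one more constraint, called an \emph{anchor}, which has only $s$ literals and the same threshold. By Hoeffding's inequality, each bad event has probability at most
\[
(K+1)\cdot2e^{-\theta^2/(4s)}=2(K+1)\,e^{-s/(16L^2)}\le p .
\]

Given a port map $\Lambda$ and a sign $\eps_e\in\{\pm1\}$ for each arc, define $y_u(\eps)$ as follows. It consists of the literals $(\Lambda(u,e),\eps_e)$ for the arcs entering $u$ and $(\Lambda(u,e),-\eps_e)$ for the arcs leaving $u$, in uniformly shuffled order. This is a constraint if $u$ is inner and an anchor if $u\in U_0$.

\begin{observation}[Rigidity]\label{obs:rigid}
Let $\phi$ be a copy with port map $\Lambda$. Suppose an assignment $\sigma$ satisfies $y_u(\eps)$ at $\phi(u)$ for every $u\notin U_L$. Then $\sigma(\phi(e))\ne\eps_e$ for some arc $e$ entering $U_L$.
\end{observation}

\begin{proof}
Let $\Phi_j$ be the sum of $\eps_e\,\sigma(\phi(e))$ over the arcs entering $U_j$. Summing over a layer gives $|\Phi_1|\le w\theta$ and $|\Phi_{j+1}-\Phi_j|\le w\theta$. So $\Phi_L\le Lw\theta=ws/2$, while $ws$ arcs enter $U_L$.
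\end{proof}

\subsection{Hiding the Template}

Fix a randomized algorithm for $n$-node networks that runs for $T<L/4$ rounds. We may assume that on any input whatsoever it respects the bandwidth, stops after $T$ rounds and outputs bits. It can then be run on a host, even with repeated identifiers. Let $\sigma$ be the assignment output by the homes. We add a last round in which each home reports its bit to the events that contain it.

\subparagraph{Two experiments.} In the \emph{null experiment}, we draw $\mathbf\Lambda$ and build its host. Each node independently gets a uniform identifier from $[n]$ and a random string. Each event node gets a list of $K$ independent uniform constraints. We run the algorithm. Independently, we draw a uniform index $i\in[K]$ and a shuffle for each template vertex. These define $y_u(\cdot)$ for the port map $\Lambda_i$. We write $\phi=\phi_i$ if $i$ is clean.

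In the \emph{planted experiment}, we also draw uniform signs $\eps$. If $i$ is clean, then before the run we overwrite a uniformly random entry of the list of $\phi(u)$ by $y_u(\eps)$, for each inner $u$. Neither experiment has anchors.

Let $\mathcal G$ be the event that $i$ is clean and that the nodes within network distance $L$ of the copy's event nodes have distinct identifiers. There are at most $2mD^{L+1}=n^{o(1)}$ such nodes, so $\Pr(\mathcal G)=1-o(1)$. The goal of this subsection is the following lemma.

\begin{lemma}[Alignment]\label{lem:align}
In the planted experiment, with probability at least $\frac12\cdot4^{-m}$, the event $\mathcal G$ holds and $\sigma(\phi(e))=\eps_e$ for all arcs $e$.
\end{lemma}

The \emph{transcript} of an event node consists of all messages on its $D$ links. It can be encoded in $O(D(T+1)\log n)\le c:=t^{41}$ bits, and it determines $\sigma$ on the node's variables. The node's \emph{view} consists of its transcript, identifier and random string.

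For a given view, let $\mathcal A$ be the set of lists with which the node, on receiving the incoming messages of the transcript, sends the outgoing ones. For a uniform list $\mathbf y$ and an independent uniform position $k\in[K]$, put
\[
\alpha=\Pr(\mathbf y\in\mathcal A),\qquad f(y)=\Pr(\mathbf y\in\mathcal A\mid \mathbf y_k=y)/\alpha .
\]
Call a constraint $y$ \emph{suspicious} for the view if $f(y)<1/2$.

\begin{claim}\label{clm:few}
In the null experiment, fix $\mathbf\Lambda$ and an event node. With probability at least $1-2^{-c}$, at most a $12c/K$ fraction of all constraints is suspicious for its view.
\end{claim}

\begin{proof}
Fix a view, let $\beta$ be the suspicious fraction, and let $S$ count the suspicious entries of a uniform list. Then $S$ is binomial with parameters $K$ and $\beta$. By Bayes' rule, $f$ is the density of $\mathbf y_k$ given $\mathbf y\in\mathcal A$. Hence $\E[S\mid\mathcal A]\le K\beta/2$. By Jensen's inequality,
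\[
\alpha\,e^{-K\beta/2}\le\E[e^{-S}]\le e^{-K\beta(1-1/e)} ,
\]
so $\beta\le8\ln(1/\alpha)/K$.

Now fix all random choices except the node's list. At most $2^c$ transcripts can occur. One that can occur does so exactly when the list is in its set $\mathcal A$, and hence with probability $\alpha$. So $\alpha<4^{-c}$ has probability at most $2^{-c}$. Otherwise $\beta\le 8c\ln4/K\le12c/K$.
\end{proof}

\begin{claim}\label{clm:typical}
In the null experiment, let $\hat\eps_e=\sigma(\phi(e))$. For each inner $u$, the probability that $i$ is clean and $y_u(\hat\eps)$ is suspicious for the view of $\phi(u)$ is $O(t^{-2})$.
\end{claim}

\begin{proof}
Fix a root event node in each host, and let $V$ be its view. Given $\mathbf\Lambda$ and a clean $i$, the inputs of the nodes are independent and invariant under automorphisms. So the view of $\phi(u)$ has the same distribution as $V$. Moreover, $y_u(\hat\eps)$ is a function of this view, the ports $\Lambda_i(u,\cdot)$ and the shuffle. Let $y$ be the value of the same function at $V$. It is defined also when $i$ is not clean. It suffices to bound the probability that $y$ is suspicious for $V$.

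The root's identifier and random string are independent of $\mathbf\Lambda$. So the mutual information satisfies $I(\mathbf\Lambda;V)\le c$. Since $\Lambda_1,\dots,\Lambda_K$ are independent, $\sum_jI(\Lambda_j;V)\le c$. The index $i$ is uniform and independent of $(\mathbf\Lambda,V)$. By Pinsker's inequality, $(\Lambda_i,V)$ is thus within total variation distance $\sqrt{c/K}$ of a pair in which the port map is drawn independently of $V$.

For such a pair, the $2s$ ports at $u$ are independent and uniform given $V$. Each entering arc then contributes a uniform literal of value $+1$, and each leaving arc a uniform literal of value $-1$. After shuffling, $y$ is uniform among the constraints with exactly $s$ literals of value $+1$. Exactly half of all literals have value $+1$. So these constraints form a fraction $\binom{2s}{s}4^{-s}\ge1/(2s+1)$ of all constraints. By Claim~\ref{clm:few}, the probability in question is at most
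\[
\sqrt{c/K}+2^{-c}+(2s+1)\cdot12c/K=O(t^{-2}),
\]
as $c/K=t^{-4}$ and $s\le t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
Fix $\mathbf\Lambda$, $i$, the identifiers, the random strings and the shuffles, such that $\mathcal G$ holds. Also fix all lists except those of the nodes $\phi(u)$ with $u$ inner. These choices have the same distribution in both experiments.

Let $\tau=(\tau_u)_{u\text{ inner}}$ be a tuple of transcripts that arises for some choice of the remaining lists. Let $\mathcal A_u,\alpha_u,f_u$ belong to the resulting views. By induction over the rounds, $\tau$ arises exactly when the list of each $\phi(u)$ lies in $\mathcal A_u$. So $\tau$ has probability $\prod_u\alpha_u$ in the null experiment. In the planted experiment with signs $\eps$, it has probability $\prod_u\alpha_uf_u(y_u(\eps))$.

Every arc has an inner endpoint, so $\tau$ determines $\hat\eps=\sigma\circ\phi$. The planted signs equal this particular vector with probability $2^{-m}$. Summing over $\tau$ and averaging over the fixed choices gives
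\[
\Pr\nolimits_{\mathrm{planted}}(\mathcal G\text{ and }\sigma\circ\phi=\eps)=2^{-m}\;\E_{\mathrm{null}}\Big[\one_{\mathcal G}\prod_{u\text{ inner}}f_u(y_u(\hat\eps))\Big].
\]
There are at most $m\le t$ inner vertices. By Claim~\ref{clm:typical}, with probability $1-o(1)$ the event $\mathcal G$ holds and every factor is at least $1/2$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:edge} and~\ref{thm:incidence}}

\begin{proof}
Suppose that the algorithm runs for $T<L/4$ rounds. Draw the planted experiment. If $\mathcal G$ holds, we turn it into a finite instance in three steps.
\begin{enumerate}
\item Keep only the nodes within network distance $L$ of the copy's event nodes. An event node that loses a variable gets the empty bad event.
\item Give $\phi(u)$ the anchor $y_u(\eps)$ for each $u\in U_0$.
\item Attach a path of new variables and empty events to one node of $\phi(U_0)$, so that there are $n$ nodes in total. Give the new nodes the unused identifiers.
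\end{enumerate}
The result is a connected $n$-node instance with distinct identifiers, $d\le D^2+1=O(\log^{160}n)$, and event probabilities at most $p$. It does not depend on the random strings.

Let $e$ be an arc entering $U_L$. The home of $\phi(e)$ is within network distance $1$ of $\phi(U_L)$. So it is at distance at least $L/3-1>T$ from every node whose input we changed, and it outputs the same bit as in the planted experiment. By Lemma~\ref{lem:align}, with probability at least $\frac12\cdot4^{-m}\ge\frac12n^{-1/2}$, the event $\mathcal G$ holds and all these bits agree with $\eps$. By Observation~\ref{obs:rigid}, the output is then not a solution.

By averaging, the algorithm fails on some fixed instance with probability at least $\frac12n^{-1/2}>1/n$. So a correct algorithm needs at least $L/4$ rounds.
\end{proof}

\section{Constructing the Hosts via Small Cancellation}\label{sec:hosts}

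In this section we prove Lemma~\ref{lem:hosts}. Recall that $m\le t$, $D=t^{40}$ and $K=t^{45}$.

\subsection{The Edge Setting}

\subparagraph{Template.} Since $2s$ is a prime power, there is a $2s$-regular graph of girth at least $8$ on $2(2s)^3$ vertices \cite{LU95}. Orient it so that all in-degrees and out-degrees are $s$. Take $L+1$ copies of its vertex set. For each arc $(a,b)$ and each $j\in[L]$, join $a$ in layer $j-1$ to $b$ in layer $j$. The projection to the original graph is injective on the edges at each vertex, so the girth is still at least $8$. Any connected component is a template of width $w\le16s^3$.

\subparagraph{Port maps.} Take $D/2$ generators and identify $[D]$ with the $D$ letters. Give each arc $e=(u,u')$ an independent uniform letter $z_e$, and put $\Lambda(u,e)=z_e$ and $\Lambda(u',e)=z_e^{-1}$. This distribution is fair.

Call $i$ clean if $\Lambda_i$ uses $m$ distinct generators and has at most one generator in common with each other $\Lambda_{i'}$. This fails with probability $O(m^2/D+Km^4/D^2)=o(1)$.

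\subparagraph{Host.} Let $\Theta$ be the disjoint union of one template for each clean $i$, labelled by $\Lambda_i$. Condition (i) of Lemma~\ref{lem:gromov} holds because no generator repeats within a component. The word on a path of length two contains two distinct generators. They determine the component, and then the word determines the path. So (ii) holds as well.

The host is the Cayley graph of $\Gamma(\Theta)$ on all $D/2$ generators. Port $z$ of $g$ is the edge to $gz$. For a generator $a$, the home of the edge from $g$ to $ga$ is $g$. Left multiplication provides the automorphisms.

This graph is simple, because no reduced word of length one or two is trivial in the group. If the word is read on a path of $\Theta$, this follows from Lemma~\ref{lem:gromov}. If not, add a path that reads it as a new component. This preserves (i), (ii) and the group, so the lemma applies again.

Finally, Lemma~\ref{lem:gromov} embeds the $i$-th component isometrically. This gives a copy with port map $\Lambda_i$ whose first and last layers are at distance $L$. \qed

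\subsection{The Incidence Setting}

\subparagraph{Template and port maps.} The template is a path $u_0,\dots,u_L$ with $s$ parallel arcs between consecutive vertices. All $2m$ values of a port map are independent and uniform.

Take generators $a_{i,j}$ for $i\in[K]$ and $j\in[L]$. Form a multigraph on $[D]$ as follows. For each $i$ and each arc $e$ from $u_{j-1}$ to $u_j$, add an edge labelled $a_{i,j}$ from $\Lambda_i(u_{j-1},e)$ to $\Lambda_i(u_j,e)$. These are $Km$ independent uniform edges.

Call $i$ clean if its $2m$ ports are distinct, it has at most one port in common with each other index, and none of its edges lies on a cycle of length at most $6$. This fails with probability at most
\[
\frac{(2m)^2}{D}+\frac{K(2m)^4}{D^2}+m\sum_{k=1}^6\frac{(2Km)^{k-1}}{D^k}=O(t^{-9}).
\]

\subparagraph{The group.} Keep only the edges of clean indices. While two vertices are disconnected or at distance above $6$, join them by an edge labelled with a new generator. The resulting graph $\Theta_0$ on $[D]$ has girth at least $7$ and diameter at most $6$. Let $\Theta$ consist of $\Theta_0$ and, for each clean $i$, a separate path that reads $a_{i,1}\cdots a_{i,L}$.

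The edges of one clean index form a matching in $\Theta_0$, which gives condition (i) of Lemma~\ref{lem:gromov}. By (i), a path of length two is determined by its word and its middle vertex. So for (ii) it suffices that the word determines the middle vertex. There are three cases.
\begin{itemize}
\item The word contains a new generator. That generator labels only one edge.
\item The word contains generators of two different indices. The middle vertex is their only common port.
\item Both generators have the same index. The word then occurs only on that index's separate path, and only once.
\end{itemize}
Let $\Gamma=\Gamma(\Theta)$, and let $\iota\colon[D]\to\Gamma$ be the embedding of $\Theta_0$.

\subparagraph{Host.} There is an event node $B_g$ and a variable node $x_g$ for each $g\in\Gamma$. For each $v\in[D]$, join $B_g$ to $x_{g\,\iota(v)^{-1}}$ by a link with port number $v$ at both ends. As $\iota$ is injective, this is a simple $D$-regular bipartite graph. Left multiplication again provides the automorphisms.

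For clean $i$, let $g_j=a_{i,1}\cdots a_{i,j}$ and $\phi_i(u_j)=B_{g_j}$. Consider an arc $e$ from $u_{j-1}$ to $u_j$ with ports $v$ and $v'$. Then $\iota(v')=\iota(v)a_{i,j}$, and therefore $g_j\,\iota(v')^{-1}=g_{j-1}\,\iota(v)^{-1}$. So both ports lead to the same variable, which we take as $\phi_i(e)$.

The separate path of index $i$ embeds isometrically. Hence the $g_j$ are distinct, and $g_L$ has word length $L$. If $B_g$ and $B_{g'}$ share a variable, then $g^{-1}g'=\iota(v)^{-1}\iota(v')$ for some $v,v'$, and this element has word length at most $6$. So the network distance from $\phi_i(u_0)$ to $\phi_i(u_L)$ is at least $2L/6$. \qed

\section{Solving the LLL in Sublogarithmic Time}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. The notation of Sections~\ref{sec:lower} and~\ref{sec:hosts} is no longer in use. For a sufficiently large constant $c_1$, let
\begin{gather*}
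q=d^{-200\lambda},\qquad \ell=\ln(1/q),\qquad \frac1\delta=c_1\Big(\Big(\frac{\ln n}{\ell^2}\Big)^{1/3}+\ln(d\ln n)\Big),\\
H=1+\lceil10\ell/\delta\rceil,\qquad R=2H,\qquad \kappa=\frac{\ell}{3\delta^2},\qquad N=d^{5R}.
\end{gather*}
Then $p\le q^{12}$ and $R\le\big((\log d\cdot\log n)^{1/3}+\log^2d\big)\poly\log\log n$. We assume $d^R\le n$, since otherwise Lemma~\ref{lem:resample}(a) solves the instance in $O(\log_dn)=O(R)$ rounds.

\subsection{Noise and Guards}

For each variable $x$, fix a step function $\psi_x$ with at most $d$ steps that maps a standard Gaussian to the distribution of $x$. To apply \emph{noise $\eta\in[0,1]$} to a value of $x$, draw a standard Gaussian $Z$ conditioned on $\psi_x(Z)$ being that value. Then output $\psi_x(Z')$, where
\begin{equation}\label{eq:noise}
Z'=(1-\eta)Z+\sqrt{1-(1-\eta)^2}\;\xi
\end{equation}
and $\xi$ is an independent standard Gaussian. Noise $0$ keeps the value, and noise $1$ redraws it.

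\begin{definition}[Heights and exposure]
A variable of \emph{height} $j\in\{0,\dots,H\}$ receives noise $\eta_j$, where $\eta_0=0$ and $\eta_j=e^{-\delta(H-j)}$ for $j\ge1$. For an assignment $X$ and heights $h$, the \emph{exposure} $r_B(X,h)$ is the probability that $B$ holds after each variable of $X$ independently receives its noise. Heights on $\vbl(B)$ are \emph{flat} if they are all equal. They form a \emph{step} if they take exactly two values and these are consecutive.
\end{definition}

The next lemma is the core of the algorithm. We prove it in Section~\ref{sec:guards}. An event may have exponentially many steps in $d$, so it cannot be protected against all of them.

\begin{lemma}[Guards]\label{lem:guard}
The node of each event $B$ can compute, without communication, an event $B^+\supseteq B$ on $\vbl(B)$ with $\Pr(B^+)\le q$ such that:
\begin{enumerate}
\item if $X\notin B^+$ and $h$ is flat, then $r_B(X,h)\le q$;
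\item for each fixed step $h$, a random $X$ satisfies $\Pr\big(X\notin B^+\text{ and }r_B(X,h)>q\big)\le e^{-\kappa}$.
\end{enumerate}
\end{lemma}

We call $B^+$ the \emph{guard} of $B$.

\subsection{The Algorithm}

\begin{algorithm}[H]\caption{LLL on the incidence network}\label{alg:main}
\begin{algorithmic}[1]
\STATE Run $R$ iterations of \Resample on the guards, and let $X$ be the result.
\STATE Choose centers among the violated guards.
\STATE Compute heights $h$ under which all exposures are at most $q$.
\STATE Split the variables around the centers into pieces of $2\lambda$ colors.
\STATE Color by color, fix the outcome of the noise.
\end{algorithmic}
\end{algorithm}

\subsubsection{Phases 1 and 2: Resampling and Centers}

After Phase~1, apply Lemma~\ref{lem:ruling} with $k=4$ to the subnetwork of the violated guards and their variables. Replace each selected variable by one of its violated guards. The resulting \emph{centers} are pairwise non-adjacent. Every violated guard is within distance $O(\log\log n)\le H$ of a center.

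A \emph{cluster} is a connected component of the centers in $G^{7R}$. Its \emph{region} consists of the events within distance $3R$ of it. Different regions are at distance more than $R\ge2$.

By Lemma~\ref{lem:resample}(b), w.h.p.\ each cluster is a subset of a connected set of $O(\log_dn)$ events. Let $\mathcal F$ be the family of all such subsets. It does not depend on $X$, and $|\mathcal F|\le n^{O(1)}$. From now on we assume that all clusters are in $\mathcal F$. A region and its neighbors then comprise at most $O(\log n)\cdot d^{3R+2}\le N$ events.

\subsubsection{Phase 3: Computing the Heights}

Initially, the variables of all events within distance $H$ of a center have height $H$. All others have height $0$. Let $\lev(B)$ be the current maximum height in $\vbl(B)$. If $B$ is not flat, let $h_B$ be the step that keeps the heights equal to $\lev(B)$ and sets all others to $\lev(B)-1$. Call $B$ a \emph{candidate} if it is not flat and $r_B(X,h_B)>q$.

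We run $R$ iterations. In each one, events issue the following requests, based on the heights at its start.
\begin{itemize}
\item \textbf{Smoothing.} Every event $B$ requests height $\lev(B)-1$ for its variables.
\item \textbf{Firing.} A candidate $B$ \emph{fires} if the pair $(\lev(B),\text{identifier of }B)$ is lexicographically larger than that of each neighboring candidate. It requests height $\lev(B)$ for its own variables and for those of all its neighbors. We call $\lev(B)$ the \emph{level} of the firing.
\end{itemize}
Each variable then takes the maximum of its height and all requests for it.

An iteration takes $O(1)$ rounds. After $k$ iterations, each variable of positive height belongs to an event within distance $H+2k$ of a center. As $H+2R+1\le3R$, every event with such a variable lies in a region. In particular, different regions do not interact.

\begin{observation}\label{obs:fire}
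Suppose $B$ fires at level $j$. Then any other firing of $B$ or of a neighbor of $B$, in the same or a later iteration, has level above $j$.
\end{observation}

\begin{proof}
Neighbors never fire in the same iteration. Afterwards all variables of these events have height at least $j$, and a candidate is not flat.
\end{proof}

\begin{lemma}\label{lem:fewfire}
W.h.p., no region contains $H$ pairwise non-adjacent events that fire.
\end{lemma}

\begin{proof}
Suppose the region of a cluster $C$ does. Let $k$ be the first iteration by whose end such events $B_1,\dots,B_H$ have fired. We describe this situation by the following data.
\begin{itemize}
\item The cluster $C\in\mathcal F$.
\item A maximal independent set $Q$ among the events of the region that fired before iteration $k$. As $|Q|<H$, there are at most $(N+1)^H$ choices.
\item All firings in the region before iteration $k$, as pairs of an event and an iteration. By Observation~\ref{obs:fire}, firings of equal level belong to distinct non-adjacent events. So there are fewer than $H$ per level and fewer than $H^2$ in total. Each is within distance $1$ of $Q$. This leaves at most $(H(d+1)R+1)^{H^2}$ choices.
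\item The events $B_1,\dots,B_H$, each with an iteration up to $k$ in which it fires. There are at most $(NR)^H$ choices.
\end{itemize}
Since $H\le\log n$, the number of descriptions is at most $\exp\big(O(\ln n+H^2\ln(d\ln n))\big)$. The hidden constant does not depend on $c_1$.

The initial heights in the region depend only on $C$, and smoothing does not look at $X$. So a description determines the heights at the start of each iteration up to $k$. It thus determines the step $h_i$ with which $B_i$ fires, and we must have $r_{B_i}(X,h_i)>q$. Also $X\notin B_i^+$, because an event with a violated guard is flat at height $H$ throughout.

For a fixed description, these are $H$ fixed conditions on disjoint sets of variables. By Lemma~\ref{lem:guard}(2) and Lemma~\ref{lem:hss}, they all hold with probability at most $(4e^{-\kappa})^H$. From $10\ell/\delta\le H\le12\ell/\delta$ we get
\[
H\kappa\ge\frac{3\ell^2}{\delta^3}\ge3c_1^3\ln n
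\qquad\text{and}\qquad
H\kappa\ge\frac{H^2}{36\delta}\ge\frac{c_1}{36}H^2\ln(d\ln n).
\]
For large $c_1$, a union bound over the descriptions completes the proof.
\end{proof}

\begin{lemma}\label{lem:heights}
W.h.p., the final heights $h$ satisfy $r_B(X,h)\le q$ for every event $B$.
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma~\ref{lem:fewfire} and fix a region. Call a request for height $j$ \emph{effective} if it raises some variable to exactly $j$. Consider an effective request for $j$ by an event $B$ in an iteration $k\ge2$. We claim that in iteration $k-1$ some variable of the region rose to height at least $j$, and to at least $j+1$ if the request is a smoothing request.

For a smoothing request, $\lev(B)$ must have become $j+1$ in iteration $k-1$. Otherwise $B$ had already made the same request.

For a firing, note that whether an event is a candidate depends only on its top and on the set of variables attaining it. These change only when one of its variables rises to its (new) top. If this happened to $B$ in iteration $k-1$, the claim holds. Otherwise $B$ was a candidate in iteration $k-1$ and did not fire, since firing would have changed these data. So it lost to a neighboring candidate $A$ with $\lev(A)\ge j$. In iteration $k$ it no longer loses to $A$. Hence a variable of $A$ rose to the top of $A$ in iteration $k-1$, which proves the claim.

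Suppose some height in the region changes in iteration $R$. The claim gives effective requests in iterations $R,R-1,\dots,1$ whose heights lie in $\{1,\dots,H\}$ and do not decrease in this order. Among the first $R-1=2H-1$ of them, at most $H-1$ are smoothing requests. So at least $H$ are firings. By Observation~\ref{obs:fire} they belong to distinct, pairwise non-adjacent events, a contradiction.

Thus nothing changes in iteration $R$. Every event is then flat or a step. There is no candidate, as the largest one would have fired. So events with a step have exposure at most $q$. For flat events with $X\notin B^+$ we use Lemma~\ref{lem:guard}(1). If $X\in B^+$, all variables of $B$ have height $H$, and the exposure is $\Pr(B)\le q$.
\end{proof}

\subsubsection{Phase 4: Splitting the Regions}

The next lemma follows from known clustering methods, applied to the $O(\log n)$ centers of each region. We give the proof in Appendix~\ref{app:pieces}.

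\begin{lemma}[Pieces]\label{lem:pieces}
In $R'=R\cdot\log^{1/\lambda}n\cdot\poly\log\log n$ rounds, the variables of each region can be partitioned into \emph{pieces}, each with a color in $[2\lambda]$, such that:
\begin{enumerate}
\item no event has variables in two pieces of the same color;
\item the subnetwork formed by the variables of a piece and their events has a known spanning tree of depth at most $R'$.
\end{enumerate}
\end{lemma}

\subsubsection{Phase 5: Fixing the Noise}

Keep $X$ and $h$ fixed, and let $Y_x$ be the result of applying noise $\eta_{h(x)}$ to $X_x$. The $Y_x$ are independent, and $Y_x=X_x$ outside the regions. By Lemma~\ref{lem:heights}, every event has probability at most $q$ under $Y$.

\begin{lemma}\label{lem:finish}
In $O(\lambda R')$ rounds we can w.h.p.\ find an outcome of $Y$ that avoids all events.
\end{lemma}

\begin{proof}
For $k=1,\dots,2\lambda$ we fix the variables of color $k$. We maintain that afterwards every event has conditional probability at most $qd^{50k}$. At the end all conditional probabilities are $0$ or $1$, and $qd^{100\lambda}<1$. So all events are avoided.

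Consider a piece $P$ of color $k$. For each event $B$ with a variable in $P$, form the auxiliary event that the conditional probability of $B$ exceeds $qd^{50k}$ once color $k$ is fixed. It depends only on $\vbl(B)\cap P$. By Markov's inequality it has probability at most $d^{-50}$. The piece has at most $N$ auxiliary events.

One \emph{trial} gives these events random identifiers from $[N^3]$ and runs $10R$ iterations of \Resample. Two identifiers coincide with probability at most $1/N$. Otherwise the trial fails with probability at most $Nd^{-10R}=1/N$, by Lemma~\ref{lem:resample}(a).

A trial uses messages of $O(\log N)$ bits, and $\log N\le5\log n$. So we can run $\Theta(\log n/\log N)$ independent trials in parallel in $O(R)$ rounds, and w.h.p.\ one of them succeeds. Each event records in which trials its auxiliary event is avoided. A bitwise AND over the spanning tree identifies a successful trial, and the piece adopts it.
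\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Algorithm~\ref{alg:main} is correct w.h.p.\ by Lemmas~\ref{lem:heights} and~\ref{lem:finish}. Phases 1--3 take $O(R)$ rounds, and Phases 4 and 5 take $O(\lambda R')$ rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For part 1, use Theorem~\ref{thm:upper} with $\lambda=\lceil2/\eps\rceil$ if $\log d\le\log^{1/3}n$. Otherwise Lemma~\ref{lem:resample}(a) gives $O(\log_dn)=O(\log^{2/3}n)$ rounds. For part 2, use Theorem~\ref{thm:upper} with $\lambda=\lfloor\log\log n\rfloor$, and Theorem~\ref{thm:incidence} with $\log(1/p)=\Theta(\log^2\log n)$.
\end{proof}

\section{Constructing the Guards via Gaussian Noise}\label{sec:guards}

In this section we prove Lemma~\ref{lem:guard}. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^k$ and let $Z\sim\gamma$. For $\eta\in(0,1]^k$, let $Z^\eta$ be obtained by applying \eqref{eq:noise} with $\eta_i$ in coordinate $i$.

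\subsection{Changing the Noise Slightly}

The point of the next lemma is that the loss is quadratic in $\delta$ and independent of the dimension. The gradient bound \eqref{eq:grad} in its proof is a standard form of the reverse logarithmic Sobolev inequality; see \cite{BGL14}.

\begin{lemma}\label{lem:gauss}
Let $A,B\subseteq\mathbb R^k$ be measurable with $\gamma(A)\ge e^{-\kappa}$, where $\kappa>0$. Let $\eta,\eta'\in(0,1]^k$ satisfy $|\ln\eta_i-\ln\eta'_i|\le\delta\le1/10$ for all $i$. Then
\[
\Pr(Z^{\eta'}\in B\mid Z\in A)\ \ge\ e^{-3\delta^2\kappa}\,\Pr(Z^{\eta}\in B\mid Z\in A)^3 .
\]
\end{lemma}

\begin{proof}
We may assume $0<\gamma(B)<1$ and, by continuity, that all noise values are below $1$. Write $\eta_i=1-e^{-t_i}$ and $u_i=\ln\eta_i$, so that $dt_i/du_i=e^{t_i}-1$. Let $P_tf(z)=\E[f(Z^\eta)\mid Z=z]$. This is the Ornstein--Uhlenbeck semigroup, run for time $t_i$ in coordinate $i$, and it is self-adjoint. Put $a=P_{t/2}\one_A$ and $b=P_{t/2}\one_B$. Then
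\[
J:=\Pr(Z\in A,\ Z^\eta\in B)=\int ab\,d\gamma .
\]
Gaussian integration by parts gives $\partial J/\partial t_i=-\int\partial_ia\,\partial_ib\,d\gamma$. Hence
\[
\frac{\partial J}{\partial u_i}=-(e^{t_i}-1)\int\partial_ia\,\partial_ib\,d\gamma .
\]

Fix $z$. We have $a(z)=\Pr(\xi\in A_z)$ for $\xi\sim\gamma$, where $A_z=\{\xi:(e^{-t_i/2}z_i+\sqrt{1-e^{-t_i}}\,\xi_i)_i\in A\}$. Differentiating the Gaussian density gives $\sqrt{e^{t_i}-1}\,\partial_ia(z)=a(z)\mu_i$, where $\mu=\E[\xi\mid\xi\in A_z]$. By Jensen's inequality, $a(z)e^{|\mu|^2}\le\E e^{\langle\mu,\xi\rangle}=e^{|\mu|^2/2}$. Therefore
\begin{equation}\label{eq:grad}
\sum_i(e^{t_i}-1)(\partial_ia)^2\le2a^2\ln(1/a),
\end{equation}
and the same holds for $b$.

Let $\pi$ be the probability measure with density $ab/J$ with respect to $\gamma$. Then $\E_\pi[1/a]=\gamma(B)/J$ and $\E_\pi[1/b]=\gamma(A)/J$. We apply Cauchy--Schwarz over $i$ together with \eqref{eq:grad}, then Cauchy--Schwarz over $\pi$, and then Jensen's inequality:
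\[
\sum_i\Big|\frac{\partial\ln J}{\partial u_i}\Big|
\le2\,\E_\pi\sqrt{\ln\tfrac1a\cdot\ln\tfrac1b}
\le2\sqrt{\ln\frac{\gamma(B)}{J}\cdot\ln\frac{\gamma(A)}{J}} .
\]
Let $\Psi=\ln(\gamma(A)/J)=-\ln\Pr(Z^\eta\in B\mid Z\in A)>0$. The right side is at most $2\sqrt{\Psi(\Psi+\kappa)}$. The derivative of $\operatorname{arsinh}\sqrt{\Psi/\kappa}$ in $\Psi$ is the reciprocal of this quantity. So $\operatorname{arsinh}\sqrt{\Psi/\kappa}$ changes by at most $\delta$ along the segment from $\ln\eta$ to $\ln\eta'$. The value $\Psi'$ at $\eta'$ thus satisfies
\[
\sqrt{\Psi'}\le\sqrt\Psi\cosh\delta+\sqrt{\Psi+\kappa}\,\sinh\delta\le e^\delta\sqrt\Psi+\sqrt\kappa\,\sinh\delta .
\]
Hence $\Psi'\le2e^{2\delta}\Psi+2\kappa\sinh^2\delta\le3\Psi+3\delta^2\kappa$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:guard}}

Let $X$ be a random assignment of $\vbl(B)$. We identify sets of assignments with their preimages in Gaussian space under the maps $\psi_x$. Let $M(X)$ be the maximum of $r_B(X,h)$ over the flat heights $h\equiv j$ with $1\le j\le H$. Let $W(X)$ be the probability, given $X$, that noise $\eta_1$ on all variables changes at least one value.

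\begin{claim}\label{clm:MW}
$\E M\le2q^6$ and $\E W\le q^3$.
\end{claim}

\begin{proof}
The first bound is Rota's maximal inequality \cite{Rota62}, whose proof we recall. Let $(Z_t)_{t\ge0}$ be the stationary Ornstein--Uhlenbeck process, let $X$ be the image of $Z_0$, and let $P_t$ run all coordinates for the same time $t$. By reversibility, $S_t=(P_t\one_B)(Z_t)$ equals $\E[\one_B(Z_0)\mid Z_u,\,u\ge t]$. So $S_t$ is a reverse martingale, and Doob's inequality gives $\E\sup_tS_t\le2\sqrt p\le2q^6$. Moreover $(P_{2t}\one_B)(Z_0)=\E[S_t\mid Z_0]$. Thus every flat exposure is $\E[S_t\mid X]$ for some $t\in(0,\infty]$, and $M\le\E[\sup_tS_t\mid X]$.

For the second bound, consider one variable and one jump point $y$ of $\psi_x$. In \eqref{eq:noise}, the Gaussians $(Z+Z')/2$ and $(Z-Z')/2$ are independent. The first has variance at least $1/2$ and the second has variance $\eta/2$. So $y$ lies between $Z$ and $Z'$ with probability at most $2\sqrt{\eta/2}/\sqrt\pi\le\sqrt\eta$. There are at most $d^2$ jump points in total, and $\eta_1\le q^{10}$. Hence $\E W\le d^2q^5\le q^3$.
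\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:guard}]
Start with $B^+=B\cup\{M>q\}\cup\{W>q\}$. This already ensures property 1. It also ensures property 2 for steps with heights $0$ and $1$, because for those $r_B(X,h)\le W(X)$ whenever $X\notin B$.

Now go through the remaining steps $h$ in any order. Let $A_h$ be the set of assignments $X$ outside the current $B^+$ with $r_B(X,h)>q$. If $\Pr(A_h)\ge e^{-\kappa}$, add $A_h$ to $B^+$. Since $B^+$ only grows, property 2 holds at the end.

It remains to bound $\Pr(B^+)$. Let $A_h$ be an added set, where $h$ has heights $j-1\ge1$ and $j$. Given $X\in A_h$, the noise of $h$ makes $B$ hold with probability above $q$. This noise is within a factor $e^\delta$ of the flat noise $\eta_j$ in every coordinate. Lemma~\ref{lem:gauss} gives
\[
\E[M\mid A_h]\ge e^{-3\delta^2\kappa}q^3=q^4 .
\]
The added sets are disjoint, so their total probability is at most $\E M/q^4$. By Claim~\ref{clm:MW} and Markov's inequality,
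\[
\Pr(B^+)\le q^{12}+2q^5+q^2+2q^2\le q .\qedhere
\]
\end{proof}

\appendix

\section{Splitting the Regions into Pieces}\label{app:pieces}

We use the clustering algorithm of \cite{RHG23}, with the balanced coloring of \cite{GGR21} in place of identifier bits.

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
Pick one variable of each center as a root. By breadth-first search, assign every variable of the region to a nearest root. This partitions the variables into at most $m=O(\log n)$ \emph{cells}, each connected through its events by a tree of depth $O(R)$. Two cells are adjacent if some event has a variable in both. Each link is used only by the cell of its variable. So in $O(R)$ rounds all cells can broadcast a message, take a minimum over their neighbors, and sum over the neighbors that chose them as parent. Cells of different regions are not adjacent.

Let $\theta=2m^{1/(2\lambda)}$ and $b=\lceil\log_{3/2}m\rceil$. We show how to delete at most a $1/\theta$ fraction of the cells of each region so that every remaining component has radius $O(\theta b^3)$ in the cell graph. These components are the pieces of the first color. We then repeat on the deleted cells. As $\theta^{2\lambda}>m$, no cell is left after $2\lambda$ colors.

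Initially every cell is a \emph{terminal}. We run $b$ stages. Each stage starts by computing a breadth-first forest of the remaining cells, rooted at the terminals. It then has two parts.

\emph{Coloring the trees.} Each tree that has an adjacent tree points to one. The pointer graph has out-degree at most one, so it can be 3-colored in $O(\log^*n)$ steps \cite{GPS88}. From the coloring we compute a maximal matching of the pointer graph. Each unmatched tree joins the matched tree that it points to. This forms groups of at least two trees and of constant diameter. Each group numbers its trees along a spanning tree and colors them red and blue alternately. Isolated trees become red. In a component with several terminals, each color gets at most $2/3$ of the terminals.

\emph{Separating the colors.} Repeat the following step $k=O(\theta b^2)$ times. Consider each blue cell that has a red neighbor and has no proper ancestor with a red neighbor. It proposes to attach its whole subtree below one red neighbor. A red tree accepts all its proposals if they contain at least $1/(\theta b)$ times as many cells as it has, and the attached cells become red. Otherwise it \emph{stops}, and the subtrees that proposed to it are deleted.

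A tree that stops has no blue neighbor afterwards and never changes again. A tree that accepts grows by a factor of at least $1+1/(\theta b)$. So all red trees stop within $k$ steps, and at most a $1/(\theta b)$ fraction of the cells is deleted in the stage. The roots of the remaining trees are the new terminals. Red and blue cells are no longer adjacent. So the number of terminals per component has dropped by a factor $2/3$, unless it was already one. After $b$ stages every component has one terminal.

It remains to bound the depth. At the start of a stage, the depths of adjacent cells differ by at most one. Blue cells keep their depth. By induction, after $j$ steps the depth of each cell exceeds its initial depth by at most $2j$. So the depth is always at most $2kb=O(\theta b^3)$, which gives the spanning trees.

Each step, and each step of the coloring, takes $O(\theta b^3R)$ rounds. The total is $O\big(\lambda b(k+\log^*n)\,\theta b^3R\big)=R\cdot\log^{1/\lambda}n\cdot\poly\log\log n$ rounds.
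\end{proof}

\end{document}
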